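\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Mat}{\mathrm{M}}
\newcommand{\sa}{\mathrm{sa}}

\begin{document}
\title[The additivity problem for quasitraces]{On the additivity problem \\ for quasitraces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how far a $2$-quasitrace on a C$^*$-algebra can be from additive.
The classical estimates of Blackadar--Handelman and Haagerup are attained, and the largest
possible value of $|\tau(a+b)-\tau(a)-\tau(b)|$, for a normalized $2$-quasitrace $\tau$ and
positive contractions $a$ and $b$, is $2-\sqrt{2}$. These facts follow from a solution of Horn's
problem for quasitraces: the spectral distributions of self-adjoint elements with sum zero are
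constrained only by Weyl's inequality with matrix coefficients, and all the possibilities occur in a
single AW$^*$-factor of type II$_1$. The sole topological ingredient is Brouwer's fixed point theorem.
\end{abstract}

\maketitle

\section{Introduction}

A quasitrace on a C$^*$-algebra is a function which behaves like a trace, except that it is
required to be additive only on commuting elements. (Throughout, \emph{quasitrace} means
$2$-quasitrace; the definition is recalled in Section 2.) Every finite AW$^*$-factor in the sense of
Kaplansky (\cite{K}) carries one, and the work of Cuntz (\cite{C}) and of Blackadar and Handelman
(\cite{BH}) shows that quasitraces govern the comparison of positive elements. Whether they
are always additive was a longstanding question, equivalent to asking whether every AW$^*$-factor
of type II$_1$ is a von Neumann algebra. Blackadar and Handelman proved in 1982 that additivity can
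fail only by a bounded factor: a normalized quasitrace $\tau$ is order preserving and satisfies
\begin{equation}\label{BH}
\tau(a+b) \leq 2\big(\tau(a)+\tau(b)\big), \qquad |\tau(x)-\tau(y)| \leq \sqrt{2}\,\|x-y\|
\end{equation}
for positive $a,b$ and arbitrary $x,y$. For $n$ summands the factor $2$ becomes $n$ (see
\cite[Proposition 1.12]{BR2}). Haagerup, on his way to proving that quasitraces on exact
C$^*$-algebras are traces (\cite{H}), obtained the finer estimates
\begin{equation}\label{Haa}
\tau(a+b)^{1/2} \leq \tau(a)^{1/2}+\tau(b)^{1/2}, \qquad
\|x+y\|_2^{2/3} \leq \|x\|_2^{2/3}+\|y\|_2^{2/3},
\end{equation}
where $\|x\|_2=\tau(x^*x)^{1/2}$.

In 2026 OpenAI constructed a quasitrace which is not a trace. In the improved form given by
Blackadar and R{\o}rdam (\cite[Theorem 2.1]{BR2}), the construction yields, for $1/2<\delta<1$,
a unital C$^*$-algebra with a normalized quasitrace and elements $x_1,\ldots,x_8$ such that
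$\sum x_i^*x_i=1$ and $\sum x_ix_i^* \leq \delta$. This shows that additivity can fail, and leaves
the quantitative problem: which values can $\tau(a+b)$ take once $\tau(a)$ and $\tau(b)$ are known?
In particular, are \eqref{BH} and \eqref{Haa} the truth, or artifacts of their proofs?

We settle this problem by answering a more precise question. A self-adjoint element $a$ has a
\emph{distribution} with respect to a normalized quasitrace $\tau$, namely the probability measure
$\mu_a$ with $\tau(f(a))=\int f\,d\mu_a$ for continuous $f$. Horn's problem asks which
distributions can occur for self-adjoint elements whose sum is zero. It was solved for matrices by
Klyachko and by Knutson and Tao (\cite{Kl}, \cite{KT}), and Bercovici, Collins, Dykema, Li, and
Timotin proved that Horn's inequalities remain valid in every finite von Neumann factor
(\cite{BCDLT}). For quasitraces the answer is quite different. Write $n_+(B)$ for the number of
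strictly positive eigenvalues of a Hermitian matrix $B$, counted with multiplicity.

\begin{theorem}
There is an AW$^*$-factor $M$ of type $\mathrm{II}_1$ such that, for any compactly supported
probability measures $\mu_1,\ldots,\mu_n$ on $\mathbb{R}$, the following are equivalent:
\begin{enumerate}
\item[(i)] some unital C$^*$-algebra with a normalized quasitrace contains self-adjoint elements
$a_1,\ldots,a_n$ with distributions $\mu_1,\ldots,\mu_n$ and with $a_1+\cdots+a_n=0$;
\item[(ii)] $M$ contains such elements;
\item[(iii)] for every $m$ and all Hermitian $m \times m$ matrices $X,B_1,\ldots,B_n$ with
$B_1+\cdots+B_n$ positive definite,
\begin{equation}\label{main}
\sum_{j=1}^n \int n_+(B_j+tX)\,d\mu_j(t) \geq m.
\end{equation}
\end{enumerate}
The three conditions are also equivalent if $a_1+\cdots+a_n=0$ is replaced by
$a_1+\cdots+a_n \geq 0$ and \eqref{main} is required only for $X=1_m$.
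\end{theorem}

\begin{theorem}
Let $\tau$ be a normalized quasitrace on a unital C$^*$-algebra, and let $M$ be as in Theorem 1.1.
\begin{enumerate}
\item[(i)] If $a_1,\ldots,a_n$ are positive, $t_j=\tau(a_j)$, and $t=\tau(a_1+\cdots+a_n)$, then
\[
\max_j t_j \leq t \leq \big(\sqrt{t_1}+\cdots+\sqrt{t_n}\big)^2.
\]
Conversely, all non-negative numbers $t_1,\ldots,t_n,t$ which satisfy these inequalities arise in this
way from positive elements of $M$.
\item[(ii)] If $a$ and $b$ are positive contractions, then
\[
|\tau(a+b)-\tau(a)-\tau(b)| \leq 2-\sqrt{2},
\]
and equality occurs in $M$.
\end{enumerate}
\end{theorem}

The inequalities in part (i) are the known ones recalled above; the converse says that there are no
others. The examples in the proof of Theorem 1.2 give two further statements.

\begin{corollary}
The factor $M$ contains self-adjoint elements $a$ and $b$ such that $a$, $b$, and $a+b$ are all
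uniformly distributed on $[0,1]$.
\end{corollary}

\begin{corollary}
The constants $2$ and $\sqrt{2}$ in \eqref{BH}, the constant $n$ for $n$ summands, and the exponents
$1/2$ and $2/3$ in \eqref{Haa} are all best possible, already for the quasitrace of $M$.
\end{corollary}

Our argument makes no use of the construction in \cite{BR2}, so it also gives a new and
short proof that an AW$^*$-factor of type II$_1$ need not be a von Neumann algebra. The two proofs have
a common outline. One rules out certain subequivalences in a universal C$^*$-algebra by testing them
on continuous families of representations, and one then extracts a quasitrace by extending a state,
as in \cite{C} and \cite{BR1}. In \cite{BR2} the test is a failure of comparison for vector bundles,
in the tradition of Villadsen (\cite{V}). We use instead positive elements in matrix algebras over
cubes. It was Toms (\cite{T}) who showed that the comparison of such elements is subject to
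topological obstructions, although every bundle over a cube is trivial. The obstruction needed here
is Lemma 3.1. It says that a subequivalence between positive parts of linear expressions in the
coordinates can be implemented by a \emph{scalar} matrix, up to an error which is small in
normalized trace norm, uniformly in the size of the matrices.

Section 2 collects the facts we need about the Cuntz semigroup and quasitraces. Theorem 1.1 is proved in
Section 3, and Theorem 1.2 and the corollaries in Section 4. Section 5 compares
\eqref{main} with the classical eigenvalue inequalities.

\section{Preliminaries}

We write $\Mat_m$ for the complex $m \times m$ matrices, $\Tr$ for their unnormalized trace, and
$a_+$, $a_-$ for the positive and negative parts of a self-adjoint element $a$. Scalars in a
non-unital algebra are understood to lie in its unitization.

Let $A$ be a C$^*$-algebra. For positive matrices $a$ and $b$ over $A$, the relation $a \precsim b$
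means that $a$ is a limit of elements $x^*bx$, with $x$ a rectangular matrix over $A$. The classes
$\langle a \rangle$ of the associated equivalence relation form, under direct sum, the ordered
semigroup $W(A)$ of \cite{C}. A \emph{dimension function} is an additive and order preserving map
$d:W(A) \to [0,\infty)$ which is bounded on the classes of positive elements of $A$. We write $d(a)$
for $d(\langle a \rangle)$.

A \emph{quasitrace} on $A$ is a function $\tau:A \to \mathbb{C}$ which is linear on commutative
C$^*$-subalgebras, satisfies $\tau(x^*x)=\tau(xx^*) \geq 0$ for all $x$ and
$\tau(a+ib)=\tau(a)+i\tau(b)$ for self-adjoint $a,b$, and extends from the upper left corner to a
function on $\Mat_2(A)$ with the same properties. It is \emph{normalized} if $A$ is unital and
$\tau(1)=1$. We shall use the following known facts; see also \cite[Section 1]{BR2}.
\begin{enumerate}
\item[(Q1)] A quasitrace is continuous and order preserving, and extends uniquely to each $\Mat_m(A)$.
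The formula $d_\tau(a)=\lim_k \tau(a^{1/k})$ gives a bijection between quasitraces and lower
semicontinuous dimension functions. The set $\{x : \tau(x^*x)=0\}$ is a closed ideal, and $\tau$
induces a faithful quasitrace on the quotient (\cite[Part II]{BH}).
\item[(Q2)] If $d$ is a dimension function, then
$\overline{d}(a)=\sup_{\varepsilon>0} d((a-\varepsilon)_+)$ defines a lower semicontinuous dimension
function $\overline{d} \leq d$ (\cite[Proposition 4.1]{R}).
\item[(Q3)] A unital C$^*$-algebra which has a normalized quasitrace has an extreme one, and hence
admits a unital $*$-homomorphism into a finite AW$^*$-factor (\cite{BH}, \cite[Section 4]{H}).
Such a factor has a unique normalized quasitrace $\tau$. It is faithful, $d_\tau(a)$ is its value on the
support projection of $a$, and projections on which it agrees are unitarily equivalent.
\end{enumerate}

\begin{lemma}
Let $a,b \in \Mat_m(A)$ be self-adjoint, and let $x$ be a matrix with $m$ rows over the unitization
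of $A$. If $a \leq b$, then $a_+ \precsim b_+$. In general,
\[
(x^*ax)_+ \precsim a_+ \quad \text{and} \quad (a+b)_+ \precsim a_+ \oplus b_+.
\]
\end{lemma}

\begin{proof}
If $a \leq b$, then $a_+^3=a_+aa_+ \leq a_+b_+a_+$, so that $a_+ \precsim b_+$. Apply this to the
inequalities $x^*ax \leq x^*a_+x$ and $a+b \leq a_++b_+$ to get the other two statements.
\end{proof}

Suppose now that $\tau$ is normalized and that $a \in A$ is self-adjoint. The \emph{tail} of $a$, or
of $\mu_a$, is the function
\[
f_a(\alpha)=\mu_a((\alpha,\infty))=d_\tau((a-\alpha)_+), \quad \alpha \in \mathbb{R}.
\]
If $a \geq 0$, then $\tau(a)=\int_0^\infty f_a$. If $\tau$ is faithful, then the spectrum of $a$ is the
support of $\mu_a$. By Lemma 2.1, $a \leq b$ implies $f_a \leq f_b$, and \emph{Weyl's inequality}
\begin{equation}\label{weyl}
f_{a+b}(\alpha+\beta) \leq f_a(\alpha)+f_b(\beta)
\end{equation}
holds for all self-adjoint $a$ and $b$. Finally, the uniqueness in (Q1) shows that the extension of
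$\tau$ to $\Mat_m \otimes \mathrm{C}^*(1,a)$ is the trace $\Tr \otimes \mu_a$. Hence, for Hermitian
$B,X \in \Mat_m$,
\begin{equation}\label{pencil}
d_\tau\big((B \otimes 1+X \otimes a)_+\big)=\int n_+(B+tX)\,d\mu_a(t).
\end{equation}

\section{The proof of Theorem 1.1}

Let $E$ be a real vector space with a basis $(x_i)_{i \in I}$, one member of which is singled out and
denoted by $x_0=e$. Let $F$ be the universal (non-unital) C$^*$-algebra generated by self-adjoint
contractions $x_i$, $i \in I$. We regard $E$ as a subspace of $F_{\sa}$, and
$(\Mat_m)_{\sa} \otimes_{\mathbb{R}} E$ as a subspace of $\Mat_m(F)_{\sa}$.

\begin{lemma}
Let $u_1,\ldots,u_l \in E$, put $U=\mathrm{diag}(u_1,\ldots,u_l)$, and let $\theta>0$. Suppose that
\[
1_m \otimes e \leq J^*UJ+\theta
\]
for some $l \times m$ matrix $J$ over $F$. Then there are vectors $v_1,\ldots,v_l \in \mathbb{C}^m$ and
Hermitian matrices $D_i \in \Mat_m$, all but finitely many of them zero, such that
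\[
1_m \otimes e=\sum_{k=1}^l v_kv_k^* \otimes u_k+\sum_{i} D_i \otimes x_i
\quad \text{and} \quad \sum_i \Tr|D_i| \leq \theta m.
\]
\end{lemma}

\begin{proof}
Choose a finite set $I_0 \subseteq I$ such that $e,u_1,\ldots,u_l$ lie in the span of
$(x_i)_{i \in I_0}$. Give $(\Mat_m)_{\sa}^{I_0}$ the inner product
$(y,z)=\sum_i \Tr(y_iz_i)$, and let $Y$ be the compact convex subset consisting of the tuples of
contractions. Each $y \in Y$ defines a representation $\pi_y:F \to \Mat_m$, which sends $x_i$ to the
transpose $y_i^{\mathsf{T}}$ for $i \in I_0$ and to zero otherwise. For $a \in F$ the map
$y \mapsto \pi_y(a)$ is continuous. We apply $\pi_y$ entrywise to matrices over $F$.

Let $\xi=\sum_{r=1}^m \delta_r \otimes \delta_r \in \mathbb{C}^m \otimes \mathbb{C}^m$, where
$(\delta_r)$ is the standard basis. Then $\|\xi\|^2=m$, and
\[
\big\langle (B \otimes y_i^{\mathsf{T}})\xi,\xi \big\rangle=\Tr(By_i), \quad B \in \Mat_m.
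\]
Every vector in $\mathbb{C}^l \otimes \mathbb{C}^m$ has the form $(C \otimes 1)\xi$ for a unique scalar
$l \times m$ matrix $C$. The equation
\[
\pi_y(J)\xi=(C(y) \otimes 1)\xi
\]
therefore defines a continuous function $y \mapsto C(y)$. Define
$D(y)=(D_i(y))_{i \in I_0}$ by
\[
1_m \otimes e-C(y)^*UC(y)=\sum_{i \in I_0} D_i(y) \otimes x_i.
\]
The $D_i(y)$ are Hermitian and depend continuously on $y$. By the choice of $C(y)$,
\begin{align*}
(D(y),y) &= \big\langle \pi_y\big(1_m \otimes e-C(y)^*UC(y)\big)\xi,\xi \big\rangle \\
&= \big\langle \pi_y(1_m \otimes e-J^*UJ)\xi,\xi \big\rangle \leq \theta m
\end{align*}
for every $y \in Y$.

We finish with the fixed point argument of Hartman and Stampacchia (\cite{HS}). Let $P$ be the nearest
point projection onto $Y$. By Brouwer's theorem there is $y \in Y$ with $P(y+D(y))=y$. This means that
$(D(y),z) \leq (D(y),y)$ for every $z \in Y$. Taking $z_i$ to be the sign of $D_i(y)$, we obtain
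$\sum_i \Tr|D_i(y)| \leq \theta m$. Put $D_i=D_i(y)$, and let $v_1,\ldots,v_l$ be the columns of
$C(y)^*$.
\end{proof}

The next lemma reduces the construction of quasitraces to linear algebra. The number $w(u)$ in its
statement is a prescribed upper bound for the dimension of the positive part of $u$.

\begin{lemma}
Let $E$ be a real vector space, let $e \in E$ be non-zero, and let $w:E \to [0,\infty]$ be a function
with the following properties:
\begin{enumerate}
\item[(a)] $w(e) \leq 1$, $w(-e)=0$, and $E$ is spanned by $e$ together with those $x$ for which
$w(x-e)=w(-x-e)=0$;
\item[(b)] whenever $u_1,\ldots,u_l \in E$ and $v_1,\ldots,v_l \in \mathbb{C}^m$ satisfy
$\sum_k v_kv_k^* \otimes u_k=1_m \otimes e$, one has $\sum_k w(u_k) \geq m$.
\end{enumerate}
Then there are a unital C$^*$-algebra $A$, a faithful normalized quasitrace $\tau$ on $A$, and a linear
map $\phi:E \to A_{\sa}$ such that $\phi(e)=1$ and
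\[
d_\tau(\phi(u)_+) \leq w(u), \quad u \in E.
\]
\end{lemma}

\begin{proof}
Observe first that for any Hermitian $G \in \Mat_m$,
\begin{equation}\label{inertia}
\sum_k v_kv_k^* \otimes u_k=G \otimes e \quad \Longrightarrow \quad \sum_k w(u_k) \geq n_+(G).
\end{equation}
Indeed, there is a rectangular matrix $T$ such that $T^*GT$ is the identity of size $n_+(G)$, and (b)
applies to the vectors $T^*v_k$.

By (a), we may choose a basis $(x_i)_{i \in I}$ of $E$ with $x_0=e$ such that $w$ vanishes on the set
\[
Z=\{-e\} \cup \{\pm x_i-e : i \neq 0\}.
\]
Form $F$ as above, let $N$ be the closed ideal generated by $\{z_+ : z \in Z\}$, and put $Q=F/N$. We
keep the same names for the images in $Q$ of elements of $E$. In $Q$ we have $0 \leq e \leq 1$ and
$-e \leq x_i \leq e$. Thus $Q$ is the hereditary subalgebra generated by $e$, and
$\langle a \rangle \leq m\langle e \rangle$ for every positive $a \in \Mat_m(Q)$.

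\emph{Step 1.} We claim that for $\theta>0$ and $u_1,\ldots,u_l \in E$,
\begin{equation}\label{obstruction}
m\langle (e-\theta)_+ \rangle \leq \sum_k \langle (u_k)_+ \rangle \ \text{ in } W(Q)
\quad \Longrightarrow \quad \sum_k w(u_k) \geq (1-\theta)m.
\end{equation}
Assume the inequality on the left, put $U=\mathrm{diag}(u_1,\ldots,u_l)$, and let $\varepsilon>0$.
Lifting to $F$, we find a matrix $J$ over $F$ and a self-adjoint $K \in \Mat_m(N)$ with
\[
\|1_m \otimes (e-\theta)_+-J^*U_+J-K\|<\varepsilon.
\]
We may take $K$ to be a finite sum of terms $R_1^*z_+R_2+R_2^*z_+R_1$, where $z \in Z$ and $R_1,R_2$ are
rows over $F$. Each such term is dominated by $R_1^*z_+R_1+R_2^*z_+R_2$. Append these elements $z$
to the list $(u_k)$, twice each, and the corresponding rows to $J$. This does not change
$\sum_k w(u_k)$, and now
\[
1_m \otimes e \leq J^*U_+J+\theta+\varepsilon.
\]
Put $g(t)=\min(1,t_+/\delta)$. As $\delta \to 0$ we have $g(U)Ug(U) \to U_+$. On replacing $J$ by
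$g(U)J$ for small $\delta$, we therefore get $1_m \otimes e \leq J^*UJ+\theta+2\varepsilon$.

Let $v_k$ and $D_i$ be as provided by Lemma 3.1, and put $S=\sum_i |D_i|$, so that
$\Tr S \leq (\theta+2\varepsilon)m$. For $i \neq 0$ write
\[
D_i \otimes x_i=(D_i)_+ \otimes (x_i-e)+(D_i)_- \otimes (-x_i-e)+|D_i| \otimes e.
\]
The first two terms on the right are sums of terms $vv^* \otimes z$ with $z \in Z$. So
\eqref{inertia} applies with
\[
G=1_m-D_0-\sum_{i \neq 0}|D_i| \geq 1_m-S.
\]
At most $\Tr S$ eigenvalues of $S$ are greater than or equal to $1$, whence
\[
\sum_k w(u_k) \geq n_+(G) \geq m-\Tr S \geq (1-\theta-2\varepsilon)m.
\]
Since $\varepsilon$ was arbitrary, \eqref{obstruction} follows.

\emph{Step 2.} Fix $0<\theta<1/2$. We construct a quasitrace $\tau_\theta$ on $Q$ such that
\begin{equation}\label{approx}
d_{\tau_\theta}((e-\theta)_+) \geq 1-2\theta \quad \text{and} \quad
d_{\tau_\theta}(u_+) \leq w(u), \quad u \in E.
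\end{equation}
Let $\Gamma$ be the Grothendieck group of $W(Q)$. For $s,s' \in W(Q)$, let $q([s]-[s'])$ be the infimum
of the numbers $\frac{1}{m}\sum_k w(u_k)$, taken over all $m \geq 1$ and all finite, possibly empty,
lists $(u_k)$ in $E$ such that
\[
ms+r \leq ms'+\sum_k \langle (u_k)_+ \rangle+r \quad \text{for some } r \in W(Q).
\]
This defines a function $q:\Gamma \to [0,\infty)$. It is finite because $\langle e \rangle$ is an order
unit and $w(e) \leq 1$. It is subadditive, and homogeneous with respect to positive integers.

Put $s_0=\langle (e-2\theta)_+ \rangle$. We check that $q([s_0]) \geq 1-2\theta$. Suppose that
$ms_0+r \leq \sum_k \langle (u_k)_+ \rangle+r$, and choose $m_0$ with $r \leq m_0\langle e \rangle$.
Applying the inequality $L$ times gives
\[
Lms_0 \leq Lms_0+r \leq L\sum_k \langle (u_k)_+ \rangle+m_0\langle e \rangle.
\]
By \eqref{obstruction}, $L\sum_k w(u_k)+m_0 \geq (1-2\theta)Lm$. Dividing by $Lm$ and letting
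$L \to \infty$ gives the required bound.

The function $q$ extends to a sublinear function on the rational vector space
$\Gamma \otimes \mathbb{Q}$. The Hahn--Banach theorem now yields an additive map $d:\Gamma \to \mathbb{R}$
with $d \leq q$ and $d([s_0])=q([s_0])$. If $s \leq s'$, then $q([s]-[s'])=0$, so $d$ is order preserving on
$W(Q)$. Also $d(u_+) \leq w(u)$ for $u \in E$, and $d(a) \leq d(e) \leq 1$ for positive $a \in Q$. Thus
$d$ is a dimension function. By (Q1) and (Q2) there is a quasitrace $\tau_\theta$ with
$d_{\tau_\theta}=\overline{d}$, and it satisfies \eqref{approx}. Note that $\tau_\theta(a) \leq \|a\|$
for positive $a \in Q$.

\emph{Step 3.} It remains to turn $e$ into a unit. Let $b_\theta=\max(e,\theta)^{-1/2}$, an element of
the unitization of $Q$, and define $\phi_\theta:E \to Q_{\sa}$ by $\phi_\theta(u)=b_\theta ub_\theta$.
Then $p_\theta=\phi_\theta(e)=\min(e/\theta,1)$ is a positive contraction, and
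$-p_\theta \leq \phi_\theta(x_i) \leq p_\theta$ for all $i$. Since
$(e-\theta)_+^{1/k} \leq p_\theta^2$ for every $k$, \eqref{approx} and Lemma 2.1 give
\[
1-2\theta \leq \tau_\theta(p_\theta^2) \leq \tau_\theta(p_\theta) \leq 1, \qquad
d_{\tau_\theta}(\phi_\theta(u)_+) \leq w(u).
\]
Let $\theta$ run through a sequence tending to zero. The limit of the $\tau_\theta$ along a free
ultrafilter is a quasitrace on $\ell^\infty(Q)$. Let $\tau$ be the faithful quasitrace that it induces on
a quotient $B$ of $\ell^\infty(Q)$, and let $\phi(u) \in B$ be the image of the bounded sequence
$(\phi_\theta(u))$. The positive contraction $p=\phi(e)$ satisfies $\tau(p)=1$ and $\tau(p-p^2)=0$, so it
is a projection. Since $-p \leq \phi(x_i) \leq p$, the range of $\phi$ lies in $A=pBp$. Finally,
\[
\tau\big(\phi(u)_+^{1/k}\big) \leq \Big(\sup_\theta \|\phi_\theta(u)\|\Big)^{1/k}w(u)
\]
whenever $w(u)$ is finite, and letting $k \to \infty$ gives $d_\tau(\phi(u)_+) \leq w(u)$.
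\end{proof}

\begin{proof}[Proof of Theorem 1.1]
We treat the two versions of the theorem together, calling them the \emph{equality case} and the
\emph{inequality case}. That (ii) implies (i) is trivial. If (i) holds and $X,B_1,\ldots,B_n$ are as in
(iii), then in either case
\[
\sum_j (B_j \otimes 1+X \otimes a_j) \geq \Big(\sum_j B_j\Big) \otimes 1.
\]
The right-hand side is positive and invertible, so \eqref{main} follows from Lemma 2.1 and
\eqref{pencil}. We must construct one factor $M$ for which (iii) implies (ii).

We first note that, in the inequality case, (iii) implies \eqref{main} for every $X \geq 0$. Choose $c>0$
such that the $\mu_j$ are supported in $[-c,c]$, and $\varepsilon>0$ such that
$\sum_j (B_j-\varepsilon c)$ is positive definite. For $|t| \leq c$,
\[
B_j+tX \geq (B_j-\varepsilon c)+t(X+\varepsilon),
\]
and multiplying on both sides by $(X+\varepsilon)^{-1/2}$ reduces the assertion to the case $X=1_m$.

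Let $\Lambda$ be the set of all tuples $\lambda=(\mu_{\lambda,1},\ldots,\mu_{\lambda,n})$, of any length,
which satisfy (iii), each labelled with the case in which it does so. Let $\mathcal{R}$ be the
hyperfinite II$_1$ factor, with trace $\mathrm{tr}$. For every pair $(\lambda,j)$ take a copy
$E_{\lambda,j}$ of $\mathcal{R}_{\sa}$ and an element $b_{\lambda,j} \in E_{\lambda,j}$ with distribution
$\mu_{\lambda,j}$. Let $E$ be the direct sum of the spaces $E_{\lambda,j}$ with all their units identified
to a single vector $e$. Equivalently, $E$ is the direct sum of $\mathbb{R}e$ and the trace zero parts of
the $E_{\lambda,j}$. Put $s_\lambda=\sum_j b_{\lambda,j}$. Let $w(u)$ be the least of the values assigned to
$u$ by the following rules, and $\infty$ if neither applies:
\begin{enumerate}
\item[$\bullet$] an element $u$ of $E_{\lambda,j}$ is assigned $d_{\mathrm{tr}}(u_+)$;
\item[$\bullet$] the element $-s_\lambda$ is assigned $0$, and so is $s_\lambda$ if $\lambda$ belongs to the
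equality case.
\end{enumerate}
Condition (a) of Lemma 3.2 holds, since $w(\pm x-e)=0$ for every contraction $x \in E_{\lambda,j}$.

To verify (b), suppose that $\sum_k v_kv_k^* \otimes u_k=1_m \otimes e$, with every $w(u_k)$ finite. For
each $k$ fix an instance of a rule which gives the value $w(u_k)$, and group the terms accordingly. We
obtain a finite sum
\[
\sum_{\lambda,j} Y_{\lambda,j}-\sum_\lambda X_\lambda \otimes s_\lambda=1_m \otimes e,
\]
where $Y_{\lambda,j} \in (\Mat_m)_{\sa} \otimes E_{\lambda,j}=\Mat_m(\mathcal{R})_{\sa}$, each $X_\lambda$ is
Hermitian, and $X_\lambda \geq 0$ in the inequality case. Comparing components in the trace zero
summands of $E$, and then in $\mathbb{R}e$, we find Hermitian matrices $B_{\lambda,j}$ with
\[
Y_{\lambda,j}=B_{\lambda,j} \otimes e+X_\lambda \otimes b_{\lambda,j}, \qquad
\sum_{\lambda,j} B_{\lambda,j}=1_m.
\]
Lemma 2.1 and \eqref{pencil}, applied in $\mathcal{R}$, give
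\[
\sum_k w(u_k) \geq \sum_{\lambda,j} d_{\mathrm{tr}}\big((Y_{\lambda,j})_+\big)
=\sum_\lambda \sum_j \int n_+(B_{\lambda,j}+tX_\lambda)\,d\mu_{\lambda,j}(t).
\]
Put $G_\lambda=\sum_j B_{\lambda,j}$, and compress $X_\lambda$ and the $B_{\lambda,j}$ to the range of
$(G_\lambda)_+$. Compression does not increase $n_+$, so by \eqref{main} the inner sum is at least
$n_+(G_\lambda)$. Since $\sum_\lambda G_\lambda=1_m$, we have $\sum_\lambda n_+(G_\lambda) \geq m$. This
proves (b).

Let $A$, $\tau$, and $\phi$ be given by Lemma 3.2. As $\tau$ is faithful, $\phi(s_\lambda) \geq 0$ for all
$\lambda$, and $\phi(s_\lambda)=0$ in the equality case. Fix $(\lambda,j)$ and let $u \in E_{\lambda,j}$. The
conclusion of Lemma 3.2, applied to $\pm(u-\alpha e)$, says that
\[
\mu_{\phi(u)}((\alpha,\infty)) \leq \mu_u((\alpha,\infty)), \qquad
\mu_{\phi(u)}((-\infty,\alpha)) \leq \mu_u((-\infty,\alpha))
\]
for every real $\alpha$. Both measures have mass one, so they are equal. Hence $u$ and $\phi(u)$ have the
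same spectrum. It follows that $\phi$ is isometric on $E_{\lambda,j}$ and takes projections to projections.
It takes orthogonal projections to orthogonal projections, because two projections are orthogonal exactly
when their sum is a projection. Approximating by elements of finite spectrum, we see that
$\phi(u^2)=\phi(u)^2$. Thus $\phi$ is a unital Jordan homomorphism on each $E_{\lambda,j}$.

By (Q3) there is a unital $*$-homomorphism $\pi$ from $A$ into a finite AW$^*$-factor $M$. Let $\sigma$ be
the normalized quasitrace of $M$, and let $\psi:\mathcal{R}_{\sa} \to M_{\sa}$ be the restriction of
$\pi \circ \phi$ to one of the $E_{\lambda,j}$. The function $p \mapsto \sigma(\psi(p))$ is additive on
orthogonal projections. If $p$ and $p'$ are orthogonal and have the same trace, then $p'=sps$ for a
self-adjoint unitary $s$. Then $\psi(s)$ is a self-adjoint unitary and
$\psi(p')=\psi(s)\psi(p)\psi(s)$, so $\sigma(\psi(p'))=\sigma(\psi(p))$. Consequently
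$\sigma \circ \psi$ agrees with $\mathrm{tr}$ on projections of rational trace. It agrees with $\mathrm{tr}$
on all projections by monotonicity, and on all of $\mathcal{R}_{\sa}$ by the spectral theorem and
continuity. Since $\psi$ commutes with the continuous functional calculus, it preserves distributions.

In particular, $M$ has projections of every dimension in $[0,1]$, and so is of type II$_1$. For each
$\lambda \in \Lambda$, the elements $a_j=\pi(\phi(b_{\lambda,j}))$ have distributions $\mu_{\lambda,j}$ and sum
$\pi(\phi(s_\lambda))$, as (ii) requires.
\end{proof}

\section{The proof of Theorem 1.2}

All of our examples come from the next lemma, which says that Weyl's bound can be attained along the whole
spectrum at once when the tails are convex. In statements about $M$, the letter $\tau$ now denotes its
normalized quasitrace.

\begin{lemma}
Let $\mu_1,\ldots,\mu_n$ be compactly supported probability measures on $[0,\infty)$ whose tails
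$f_1,\ldots,f_n$ are convex on $[0,\infty)$. For $\gamma \geq 0$ put
\[
h(\gamma)=\min\Big(1,\ \min\Big\{\sum_j f_j(\alpha_j) : \alpha_j \geq 0,\ \sum_j \alpha_j=\gamma\Big\}\Big).
\]
Then there are positive elements $a_1,\ldots,a_n \in M$ with distributions $\mu_1,\ldots,\mu_n$ whose sum has
tail $h$ on $[0,\infty)$.
\end{lemma}

\begin{proof}
Each $f_j$ is continuous on $[0,\infty)$, being convex and right continuous, and equals $1$ on
$(-\infty,0)$. The function $h$ is continuous, non-increasing, and eventually zero. Extended by $1$ on
$(-\infty,0)$, it is the tail of a compactly supported probability measure $\nu$. We claim that
\begin{equation}\label{trace}
\Tr h(b_1+\cdots+b_n) \leq \sum_j \Tr f_j(b_j)
\end{equation}
for all Hermitian $b_1,\ldots,b_n \in \Mat_m$. Put $b=\sum_j b_j$.

Suppose first that every $b_j$ is positive. If $\eta$ is a unit eigenvector of $b$, then by the definition
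of $h$ and Jensen's inequality,
\[
h(\langle b\eta,\eta \rangle) \leq \sum_j f_j(\langle b_j\eta,\eta \rangle)
\leq \sum_j \langle f_j(b_j)\eta,\eta \rangle.
\]
Summing over an orthonormal basis of eigenvectors gives \eqref{trace}. In general, let $k_j$ be the number
of negative eigenvalues of $b_j$. Replace these eigenvalues by a positive number at which $f_j$ vanishes,
and call the result $b_j'$. Then $\Tr f_j(b_j)=k_j+\Tr f_j(b_j')$. The matrices $b$ and $b'=\sum_j b_j'$
differ by a matrix of rank at most $k=\sum_j k_j$, so their numbers of eigenvalues in any half-line differ by
at most $k$. Since $h$ is monotone with values in $[0,1]$, this gives $\Tr h(b) \leq k+\Tr h(b')$, and
\eqref{trace} follows from the positive case.

We now verify condition (iii) of Theorem 1.1, in the inequality case, for $\mu_1,\ldots,\mu_n$ together
with the reflection of $\nu$ in the origin. Let $B_0+B_1+\cdots+B_n$ be positive definite, and put
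$b_j=-B_j$ for $j \geq 1$. Then $B_0-b$ is positive definite, so $n_+(B_0-\gamma)$ is at least the number of
eigenvalues of $b$ in $[\gamma,\infty)$. The integral of the latter number with respect to $\nu$ is
$m-\Tr h(b)$. Therefore
\[
\int n_+(B_0-\gamma)\,d\nu(\gamma)+\sum_{j=1}^n \int n_+(B_j+t)\,d\mu_j(t)
\geq m-\Tr h(b)+\sum_{j=1}^n \Tr f_j(b_j),
\]
which is at least $m$ by \eqref{trace}. Theorem 1.1 provides $a_1,\ldots,a_n,c \in M$ with distributions
$\mu_1,\ldots,\mu_n,\nu$ and with $c \leq a_1+\cdots+a_n$. The $a_j$ are positive because $\tau$ is faithful.
The tail of their sum is at least $f_c=h$, and is at most $h$ by \eqref{weyl}.
\end{proof}

\begin{proof}[Proof of Theorem 1.2]
(i) The lower bound holds because $\tau$ is order preserving. If $r_1,\ldots,r_n>0$ have sum one, then
\eqref{weyl} gives $f_{a_1+\cdots+a_n}(\gamma) \leq \sum_j f_{a_j}(r_j\gamma)$. Integrating, we get
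$t \leq \sum_j t_j/r_j$, and the infimum of the right-hand side is $(\sum_j \sqrt{t_j})^2$.

For the converse we may discard those $t_j$ which are zero, and then rescale so that the numbers
$r_j=\sqrt{2t_j}$ have sum one. Apply Lemma 4.1 with $f_j(\alpha)=(r_j-\alpha)_+$ for $\alpha \geq 0$. Here
$h(\gamma)=(1-\gamma)_+$, so we obtain positive elements with
\begin{equation}\label{top}
\tau(a_j)=\frac{r_j^2}{2}=t_j, \qquad \tau\Big(\sum_j a_j\Big)=\frac{1}{2}=\Big(\sum_j \sqrt{t_j}\Big)^2.
\end{equation}
Next apply Lemma 4.1 with $f_j(\alpha)=(1-\alpha)_+$, for which $h(\gamma)=\min(1,(n-\gamma)_+)$. We obtain
elements $c_1,\ldots,c_n$, each uniformly distributed on $[0,1]$, whose sum is uniformly distributed on
$[n-1,n]$. Put $y_j=1-c_j$. Then
\begin{equation}\label{bottom}
y_1,\ldots,y_n \ \text{ and } \ y_1+\cdots+y_n \ \text{ are uniformly distributed on } [0,1].
\end{equation}
The positive elements $a_j'=2t_jy_j$ satisfy $\tau(a_j')=t_j$ and
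$\sum_j a_j' \leq 2(\max_j t_j)\sum_j y_j$, so that $\tau(\sum_j a_j')=\max_j t_j$. Both endpoints are
therefore attained. For $0 \leq s \leq 1$ put
\[
a_j(s)=\frac{t_j\big(sa_j+(1-s)a_j'\big)}{\tau\big(sa_j+(1-s)a_j'\big)}.
\]
The denominator is at least $t_j/2$, and $\tau(a_j(s))=t_j$. By continuity, $\tau(\sum_j a_j(s))$ takes
every value between the endpoints.

(ii) Put $\kappa=1/\sqrt{2}$ and $\rho=1-\kappa$, so that $2\rho=2-\sqrt{2}<\kappa$ and
$2\kappa\rho=1-2\rho$. For positive $a$ and $s \geq 0$, let
$\lambda_a(s)=\min\{\alpha \geq 0 : f_a(\alpha) \leq s\}$. Then $\tau(a)=\int_0^1 \lambda_a$, and
\eqref{weyl} gives
\[
\lambda_{a+b}(s+t) \leq \lambda_a(s)+\lambda_b(t).
\]
We integrate this inequality against a probability measure $\omega$ in the $(s,t)$-plane. Spread mass $\rho$
uniformly over the segment from $(0,0)$ to $(2\rho,0)$. Spread mass $\kappa\rho/2$ uniformly over each of
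the segments from $(2\rho,0)$ to $(\kappa,\rho)$ and from $(2\rho,0)$ to $(\rho,\kappa)$. Let $\omega$ be the
sum of these three measures and of their reflections in the diagonal. Its total mass is
$2\rho+2\kappa\rho=1$, and $s+t$ is uniformly distributed on $[0,1]$ with respect to $\omega$.

The two marginals of $\omega$ coincide. Each consists of an atom of mass $\rho$ at $0$ and a density on
$[0,\kappa]$. On $(0,2\rho)$ this density is $\frac{1}{2}+\frac{\kappa}{2}+\frac{\rho}{2}=1$. On
$(2\rho,\kappa)$ it is constant, and so equals $1$ there too, since $\rho+\kappa=1$. If $a$ and $b$ are
positive contractions, we conclude that
\[
\tau(a+b)=\int \lambda_{a+b}(s+t)\,d\omega
\leq 2\rho+\int_0^\kappa (\lambda_a+\lambda_b) \leq 2-\sqrt{2}+\tau(a)+\tau(b).
\]
Applying this to $1-a$ and $1-b$ gives the inequality in the other direction.

To see that equality occurs, apply Lemma 4.1 with $f_1(\alpha)=f_2(\alpha)=\kappa(1-\alpha)_+$, for which
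$h(\gamma)=\min(1,\kappa(2-\gamma)_+)$. We obtain positive contractions $a,b \in M$ with
$\tau(a)=\tau(b)=\kappa/2$ and
\[
\tau(a+b)=\int_0^2 h=2-\frac{1}{2\kappa}=2-\kappa.
\]
Thus $\tau(a+b)-\tau(a)-\tau(b)=2-2\kappa=2-\sqrt{2}$.
\end{proof}

\begin{proof}[Proof of Corollaries 1.1 and 1.2]
Corollary 1.1 is \eqref{bottom} with $n=2$. Taking $t_1=\cdots=t_n$ in \eqref{top} gives
$\tau(\sum_j a_j)=n\sum_j \tau(a_j)$, which accounts for the constants $2$ and $n$ and for the exponent
$1/2$. When $n=2$, the same elements satisfy $\tau(a_j^2)=1/24$ and $\tau((a_1+a_2)^2)=1/3$. Hence
$\|a_1+a_2\|_2=2^{3/2}\|a_1\|_2=2^{3/2}\|a_2\|_2$, and the exponent $2/3$ cannot be increased.

For the constant $\sqrt{2}$, apply Lemma 4.1 with $f_1(\alpha)=\frac{1}{2}(2-\alpha)_+$ and
$f_2(\alpha)=\frac{1}{2}(1-\alpha)_+$. Then $a_1$ is uniformly distributed on $[0,2]$ and $a_1+a_2$ on
$[1,3]$, while $a_2$ is a contraction whose support projection $p$ has $\tau(p)=1/2$. From
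$a_1+a_2 \leq a_1+p \leq a_1+1$ we get $\tau(a_1+p)=\tau(a_1)+1$. Choose a unitary $u \in M$ with
$upu^*=1-p$, and put
\[
y=a_1+iua_1u^*, \qquad x=(a_1+p)+iu(a_1+p)u^*.
\]
Then $x-y=p+i(1-p)$ is unitary, and $\tau(x)-\tau(y)=1+i$.
\end{proof}

\section{Some remarks on the eigenvalue problem}

For $m=1$ the inequalities \eqref{main} amount to Weyl's inequalities, and for larger $m$ they are Weyl's
inequalities with matrix coefficients. In view of Lemma 4.1 one may wonder whether the coefficients add
anything. They do, even for two projections.

\begin{lemma}
Let $\tau$ be a normalized quasitrace, and let $p$ and $q$ be projections with $\tau(p)=\tau(q)=s$. Then
\[
f_{p+q}(1-r)+f_{p+q}(1+r) \leq 2s, \quad 0<r<1.
\]
\end{lemma}

\begin{proof}
Choose rank one projections $b_1,b_2 \in \Mat_2$ whose sum has eigenvalues $1 \pm r$. By
\eqref{pencil}, the positive parts of $1 \otimes p-b_1 \otimes 1$ and $1 \otimes q-b_2 \otimes 1$ each have
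dimension $s$, and the positive part of the sum of these two elements has dimension
$f_{p+q}(1-r)+f_{p+q}(1+r)$. Now apply Lemma 2.1.
\end{proof}

\noindent
For $0<s \leq 1/2$, the function $h$ formed from these two distributions as in Lemma 4.1 has
$h(1-r)+h(1+r)=3s$. So convexity cannot be omitted from that lemma, and the inequalities with $m=1$ do not
suffice in Theorem 1.1. The estimate in Lemma 5.1 also follows from the classical description of a pair of
projections. Theorem 1.1 says that every restriction on the distributions in a sum, whatever its
origin, is a consequence of arguments as simple as the one just given.

When $X=1_m$, the left-hand side of \eqref{main} depends only on the eigenvalues of $B_1,\ldots,B_n$, and the
possible eigenvalues of Hermitian matrices with positive sum are described by Horn's inequalities
(\cite{F}). In the inequality case the criterion is thus explicit, and the classical problem enters it in a dual
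role: its solutions index the inequalities for quasitraces. We do not know whether, in the equality case, it is
enough to require \eqref{main} for $X=\pm 1_m$.

Finally, the representations used in Lemma 3.1 are all finite dimensional. For fixed $m$ they assemble into a
$*$-homomorphism from $F$ to $\mathrm{C}(Y,\Mat_m)$, an algebra with contractible spectrum on which every
quasitrace is a trace. No single cube carries the failure of additivity. It appears because the bound in
\eqref{obstruction} holds with the same constant for every $m$.

\end{document}
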